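\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmmain}{Theorem \ref{thm:main}}
\newtheorem*{thmmi}{Theorem \ref{thm:mi}}
\newtheorem*{lement}{Lemma \ref{lem:entropy}}
\newtheorem*{propdisc}{Proposition \ref{prop:disc}}
\newtheorem*{propbound}{Proposition \ref{prop:apriori}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\V{\mathcal{V}}
\def\En{\mathcal{E}}
\def\Ha{\mathcal{H}}
\def\B{\mathfrak{B}}
\def\cu{\mathfrak{c}}
\def\ind{\mathbf{1}}
\def\Id{\mathrm{Id}}
\def\Tr{\mathrm{Tr}}
\def\d{\delta}
\def\e{\varepsilon}
\def\l{\ell}
\def\wt{\widetilde}

\title{A corner law for the harmonic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
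\maketitle

\begin{abstract}
The massless harmonic lattice on $\Z^2$ is a basic example for the area law of
entanglement entropy. Casini and Huerta predicted in \cite{CH} that each corner
of a region lowers its entropy by a multiple of the logarithm of its size, with
a coefficient that depends only on the angle. We prove this for the von Neumann
entropy of every polygon with integer vertices, and express the coefficient
through three-dimensional Brownian loops. For R\'enyi entropies of integer order
we also obtain the constant term. Finally, we show that the mutual information
of two separated regions has a M\"obius invariant scaling limit. The proofs
rewrite entropies as determinants of harmonic extension operators, following
the treatment of spanning trees by Benoist and Dub\'edat \cite{BD}.
\end{abstract}

\tableofcontents

\section{Introduction}

We want to determine how the entanglement entropy of a large polygon in the
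critical harmonic lattice depends on its corners. This model has one quantum
oscillator at each site of $\Z^2$, with Hamiltonian
$\frac12\sum_x\pi_x^2+\frac12\sum_{x\sim x'}(\varphi_x-\varphi_{x'})^2$. In its
ground state, a finite set $E\subset\Z^2$ has a von Neumann entropy $S(E)$ and
R\'enyi entropies $S_n(E)$, whose definitions are recalled in
Section~\ref{sec:entropy}. For $A\subset\R^2$ and an integer $N\geq2$, we write
$A_N=NA\cap\Z^2$.

\begin{thm}\label{thm:main}
There are functions $\sigma$ and $a$ such that the following holds. Let $A$ be a
polygon with vertices $v\in\Z^2$, interior angles $\theta_v$, and edges $e$ with
inward normals $n_e$. For every $\e>0$, as $N\to\infty$,
$$
S(A_N)=N\sum_e\sigma(n_e)\,|e|\;-\;\log N\sum_v a(\theta_v)\;+\;O\big((\log N)^\e\big).
$$
The coefficient $a(\theta)=a(2\pi-\theta)$ is given by \eqref{eq:az} and
\eqref{eq:a} below, and is strictly positive for $\theta\neq\pi$. For every
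integer $n\geq2$, there are likewise $\sigma_n$, $a_n$, $c_n(A)$ and
$\gamma_n>0$ such that
$$
S_n(A_N)=N\sum_e\sigma_n(n_e)\,|e|-\log N\sum_v a_n(\theta_v)+c_n(A)+O(N^{-\gamma_n}).
$$
\end{thm}

The linear term is the area law of \cite{BKLS,Sr}. The logarithmic term was
predicted by Casini and Huerta \cite{CH} from a replica computation in the
continuum field theory. It has been tested numerically \cite{CH,Hel}, and serves
as a signature of quantum critical points (see e.g.\ \cite{BMW}). Part of the
statement is that $a(\theta)$ does not depend on how the corner is oriented with
respect to the lattice.

We begin by turning the entropy into a problem of potential theory. Consider the
process on $\Z^2\times\R$ made of a continuous-time random walk and an
independent Brownian motion. Let $\Ha_E$ be the operator that extends a function
harmonically from $E\times\{0\}$ to $E^c\times\{0\}$, and then back
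(Definition~\ref{def:H}). Its spectrum lies in $[0,1)$, and we set
$$
D_E(z)=\log\det(\Id-z\Ha_E)-\log\det(\Id-\Ha_E),\qquad z\in\C\setminus[1,\infty).
$$

\begin{lement}
We have
$$
S(E)=\frac12\int_0^\infty\frac{D_E(-\tau^2)}{(1+\tau^2)^{3/2}}\,d\tau,
\qquad
S_n(E)=\frac1{2(n-1)}\sum_{j=1}^{n-1}D_E\Big(\cos^2\frac{\pi j}n\Big).
$$
\end{lement}

For $|z|<1$, the determinant is a sum over loops. Given $B\subset\R^2$ and a loop
$\l$ in $\R^3$, let $k_B(\l)$ be the number of round trips that $\l$ makes
between $B\times\{0\}$ and $B^c\times\{0\}$, and let
$\phi_B(\l)=1-z^{k_B(\l)}$. Take two half-planes $\Pi,\Pi'$ whose intersection is
a wedge of angle $\theta<\pi$. With $\beta_1$ a Brownian bridge from $0$ to $0$ in
$\R^3$, of duration $1$ and generator $\Delta$, define
\begin{equation}\label{eq:az}
a(\theta;z)=(4\pi)^{-3/2}\int_{\R^3}
\mathbb E\big[(\phi_\Pi+\phi_{\Pi'}-\phi_{\Pi\cap\Pi'}-\phi_{\Pi\cup\Pi'})(w+\beta_1)\big]\,dw .
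\end{equation}
We also put $a(2\pi-\theta;z)=a(\theta;z)$, $a(\pi;z)=0$ and
$a_A(z)=\sum_va(\theta_v;z)$.

\begin{propdisc}
For $z_0<1$ there is $\gamma>0$ such that, uniformly for $|z|\leq z_0$,
$$
D_{A_N}(z)=Nb_A(z)-a_A(z)\log N+c_A(z)+O(N^{-\gamma}).
$$
\end{propdisc}

This settles the R\'enyi entropies. The von Neumann entropy involves the whole
negative axis, where the loop expansion is no longer available. The main step of
the paper is a bound that holds there, and that grows slowly enough in $z$ to be
integrated. For $0<\d<1$, let
$$
\Omega_\d=\Big\{z:\ \big|\arg(\tfrac34-z)\big|<\frac{\pi}{1+\d}\Big\},
\qquad M=M(z)=1+|z|^{1/2}.
$$

\begin{propbound}
There is a holomorphic function $\widehat b_A$ such that, on $\Omega_\d$,
$$
\big|D_{A_N}(z)-D_{A_N}(0)-N\widehat b_A(z)\big|\leq C\,M^{1+\d}\log N .
$$
\end{propbound}

It will follow that $a(\theta;\cdot)$ continues analytically to
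$\C\setminus[1,\infty)$, and that the coefficient in Theorem~\ref{thm:main} is
\begin{equation}\label{eq:a}
a(\theta)=\frac12\int_0^\infty\frac{a(\theta;-\tau^2)}{(1+\tau^2)^{3/2}}\,d\tau .
\end{equation}
The same estimates give a scaling limit when the divergent terms cancel.

\begin{thmmi}
Let $A,B\subset\R^2$ be bounded Lipschitz domains with disjoint closures. Then
$S(A_N)+S(B_N)-S(A_N\cup B_N)$ converges to a positive, M\"obius invariant limit.
\end{thmmi}

Our starting point is the argument of Benoist and Dub\'edat \cite{BD}. They write
an alternating product of divergent Laplacian determinants as one determinant
of harmonic extension operators between two cuts, which is also the exponential
of a mass of loops (see also \cite{Dub,LJ}). The cuts are a macroscopic distance
apart, so the operators are smoothing and the determinant converges. Our two
cuts touch along the boundary of $E$, and $\Ha_E$ is not smoothing. However, if
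two sets agree in a region, the difference of their resolvents reaches the
middle of that region only through a harmonic extension across a gap. The new
difficulty is to measure this smoothing when $z$ is large. To count dimensions we
combine the Caccioppoli and Poincar\'e inequalities, as Bebendorf and Hackbusch
\cite{BH} do for elliptic Green functions. A direct count gives $M^3$, whereas we
need an exponent below $2$, so we refine it along the boundary of the set.
Isolating corners by means of Brownian bridges goes back to Kac \cite{Kac}, and
the use of strong subadditivity for the sign of $a$ comes from \cite{HT}.

To our knowledge, earlier rigorous results on this model concern the leading
order: area laws for the massive lattice \cite{PEDC}, and for half-spaces in the
massless one \cite{CEP}; see the survey \cite{ECP}. The closest theorem about
corners that we know of is due to Bollmann \cite{Bol}, for the continuum massless
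Dirac operator in a cube. It gives a logarithmic upper bound for analytic test
functions and a logarithmic asymptotic for polynomials of low degree. The von
Neumann entropy belongs to neither class. We do not obtain a constant term for
$S$, and we do not rederive from \eqref{eq:az} the differential equations by
which the corner coefficients are evaluated in \cite{CH}.

Section~\ref{sec:background} fixes notation and proves the determinantal
identities. Section~\ref{sec:bounds} contains the bounds on $\Omega_\d$. In
Section~\ref{sec:disc} we compare lattice loops with Brownian loops. The two are
combined in Section~\ref{sec:law}, which proves Theorems~\ref{thm:mi}
and~\ref{thm:main}.

\section{Background}\label{sec:background}

\subsection{Planar sets}

We use the following conventions.

\begin{itemize}
\item A \emph{polygon} is a compact region bounded by finitely many disjoint
simple closed polygonal curves with vertices in $\Z^2$. For an edge $e=[v,v']$,
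$\Pi_e$ is the closed half-plane that agrees with the polygon near the middle of
$e$, and $\Sigma_e$ is the strip $\{x:0\leq(x-v)\cdot(v'-v)<|e|^2\}$. For a
vertex $v$, $W_v$ is the closed wedge that agrees with the polygon near $v$.

\item Polygons and bounded Lipschitz domains $A$ have the \emph{corkscrew
property}: for $r\leq cN$, a disc of radius $r$ centred on the boundary of $NA$
contains a disc of radius $cr$ inside $NA$, and another one outside. Wedges and
half-planes have this property for all $r$.

\item Given a centre $x_0\in\Z^2$, we write
$\square(r)=\{x\in\Z^2:|x-x_0|_\infty\leq r\}$ and $\B(r)=\square(r)\times[0,r]$.
A \emph{bump at scale} $r\geq1$ is a function on $\Z^2$ that is bounded by $1$,
vanishes outside $\square(r)$, and varies by at most $1/r$ along each edge.

\item For $E\subset\Z^2$, $\partial E$ is the set of endpoints of the edges
joining $E$ to $E^c$. We call $E$ \emph{regular} in $\square(r)$ if, for
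$1\leq s\leq r$, the set $\partial E\cap\square(r)$ can be covered by
$\Lambda r/s$ squares of side $s$. Half-planes are regular in every square. So
are the sets $A_N$, for $A$ as above, with $\Lambda$ independent of $N$.

\item Constants $c,C,\gamma>0$ may change from line to line. They may depend on
the shapes $A,B$ and on $\d,\Lambda,z_0$, but not on $N$, $r$ or $z$.
\end{itemize}

\subsection{Harmonic analysis}

\subsubsection{The energy space}

Let $Kf(x)=\sum_{x'\sim x}(f(x)-f(x'))$ and $Q=K^{1/2}$. The symbol $\omega(\xi)$
of $Q$ is comparable to $|\xi|$ on $[-\pi,\pi]^2$. Let $\V$ be the Hilbert space of
complex functions on $\Z^2$ whose Fourier transform is in $L^2(\omega\,d\xi)$, with
norm $\|f\|^2=\langle f,Qf\rangle$. As $1/\omega$ is integrable, these functions
vanish at infinity and $|f(x)|\leq C\|f\|$. Finitely supported functions are dense
in $\V$.

For any $E\subset\Z^2$, let $\V_E$ be the closed span of $\{\ind_x:x\in E\}$, and
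let $P_E$ be the orthogonal projection of $\V$ on $\V_E$. Thus $P_Ef=0$ if and
only if $Qf=0$ on $E$.

\begin{defn}\label{def:H}
We denote by $\Ha_E$ the operator $P_EP_{E^c}$ acting on $\V_E$. It is
self-adjoint, with spectrum in $[0,1]$. For $z\notin[1,\infty)$, let
$R_E=(\Id-z\Ha_E)^{-1}$. We set $g_E(x)=(\Ha_ER_E\ind_x)(x)$ for $x\in E$, and
$g_E(x)=0$ otherwise.
\end{defn}

Note that $g_\emptyset=g_{\Z^2}=0$. The domain $\Omega_\d$ is star-shaped about
$0$ and stays away from $1$. Hence
\begin{equation}\label{eq:sector}
|1-z\lambda|\geq c\,(1+|z|\lambda)\qquad(z\in\Omega_\d,\ 0\leq\lambda\leq1),
\end{equation}
and the spectral theorem gives
\begin{equation}\label{eq:trivial}
|g_E(x)|\leq CM^{-2}\qquad(z\in\Omega_\d).
\end{equation}

The operator $Q$ becomes local in one more dimension. On $\Z^2\times\R$ we
integrate with respect to the product of counting and Lebesgue measures. The
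gradient $\nabla F$ consists of $\partial_yF$ and of the differences along
horizontal edges, and $F$ is \emph{harmonic} where $\partial_y^2F=KF$. When we
integrate over a box, only the edges inside that box are counted. Let
$\En(F,G)=\int_{y>0}\nabla F\cdot\overline{\nabla G}$ and $\En(F)=\En(F,F)$.

For $f\in\V$, the function $\wt f(\cdot,y)=e^{-yQ}f$ is harmonic for $y>0$, and
$\En(\wt f)=\|f\|^2$. Integrating by parts, for Lipschitz $G$ with bounded support,
\begin{equation}\label{eq:green}
\En(\wt f,G)=\sum_xQf(x)\,\overline{G(x,0)} .
\end{equation}

\subsubsection{Three elementary estimates}

We use the local norms $[F]_r^2=\int_{\B(r)}\big(|\nabla F|^2+r^{-2}|F|^2\big)$.

\begin{lem}\label{lem:norms}
For $f\in\V$, $r\geq1$ and $\chi$ a bump at scale $r$, we have
$[\wt f]_r\leq C\|f\|$ and $\|\chi f\|\leq C[\wt f]_{2r}$.
\end{lem}

\begin{proof}
Split $f$ at frequency $1/r$. The high frequencies have squared $\ell^2$ norm at
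most $Cr\|f\|^2$. By Cauchy--Schwarz, the low ones have squared supremum norm at
most $Cr^{-1}\|f\|^2$. So $\sum_{\square(r)}|f|^2\leq Cr\|f\|^2$. Applying this to
$e^{-yQ}f$ and integrating over $y\leq r$ gives the first bound.

For the second, let $G=\chi(x)(1-y/r)_+\wt f$. By \eqref{eq:green},
$\|\chi f\|^2=\En(\wt{\chi f},G)\leq\|\chi f\|\,\En(G)^{1/2}$, and
$\En(G)\leq C[\wt f]_{2r}^2$.
\end{proof}

\begin{lem}[Product rule]\label{lem:product}
Let $\eta$ be real and $L$-Lipschitz. Let $J^2$ be the integral of $|F|^2+|G|^2$
over a box that contains the support of $\eta$ and its horizontal neighbours. Then
$$
\big|\En(F,\eta^2G)-\En(\eta F,\eta G)\big|
\leq CLJ\big(\En(\eta F)^{1/2}+\En(\eta G)^{1/2}+LJ\big).
$$
The same holds for the Dirichlet form of the whole of $\Z^2\times\R$.
\end{lem}

\begin{proof}
The edge $xx'$ contributes to the difference the quantity
$$
(\eta_x-\eta_{x'})\Big[F_x(\eta_{x'}\bar G_{x'}-\eta_x\bar G_x)
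+\bar G_x(\eta_xF_x-\eta_{x'}F_{x'})+\bar G_xF_{x'}(\eta_{x'}-\eta_x)\Big].
$$
The vertical direction contributes
$\eta'[\bar G(\eta F)'-F(\eta\bar G)'-\eta'F\bar G]$. We conclude by Cauchy--Schwarz.
\end{proof}

We will also use the Poincar\'e inequality: if $F$ has mean zero on a box of
diameter $O(h)$, then $\int|F|^2\leq Ch^2\int|\nabla F|^2$ on that box. For $h<1$,
the boxes we use are vertical segments of length at most $h$. Cubes of $\R^3$ are
identified with their intersection with $\Z^2\times\R$.

\begin{lem}[Interior approximation, after \cite{BH}]\label{lem:interior}
For $\d>0$ there are $s_0\geq1$ and $C$ with the following property. Let $\cu$ be
a cube of side $s\geq s_0$, and let $0<\e<1$. There are at most $C\e^{-\d/3}$
homogeneous linear conditions under which any $F$ harmonic in $2\cu$ satisfies
$\int_\cu|F|^2\leq\e^2\int_{2\cu}|F|^2$.
\end{lem}

\begin{proof}
Fix an integer $k>9/\d$, and go from $2\cu$ down to $\cu$ through $2k$ equal steps
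of concentric cubes. A harmonic function is orthogonal to $\eta^2F$ for the
Dirichlet form. Lemma~\ref{lem:product} therefore bounds $\int|\nabla F|^2$ on
each cube by $Cs^{-2}\int|F|^2$ on the previous one. Cut the next cube into
$O(\lambda^{-3})$ boxes of diameter $O(\lambda s)$, and require $F$ to have mean
zero on each. Two steps then multiply the $L^2$ norm by at most $C\lambda$. Repeat
$k$ times, with $\lambda=c\e^{1/k}$.
\end{proof}

\subsection{Determinants and loops}

\subsubsection{Loop measures}

Let $\beta_t$ be the Brownian bridge of duration $t$ from $0$ to $0$ in $\R^3$,
with generator $\Delta$. Let $\beta_t^\#$ be the corresponding bridge of the
process on $\Z^2\times\R$ with generator $\partial_y^2-K$. The return density of
this process is $q_t=(4\pi t)^{-3/2}(1+O(1/t))$ for $t\geq1$. For a function
$\Phi$ of a rooted loop, let
$$
m_t(\Phi)=(4\pi t)^{-3/2}\int_{\R^3}\mathbb E\,\Phi(w+\beta_t)\,dw,\qquad
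m_t^\#(\Phi)=q_t\int_{\Z^2\times\R}\mathbb E\,\Phi(w+\beta^\#_t)\,dw .
$$
The loop measures \cite{LW,LJ} are $\mu=\int_0^\infty m_t\,dt/t$ and
$\mu^\#=\int_0^\infty m_t^\#\,dt/t$. As a measure on unrooted loops up to
reparametrization, $\mu$ is invariant under similarities, and under inversion by
\cite[Lemma 4.1]{JL}.

We write $x(\l)\in\R^2$ for the horizontal position of the root. The \emph{width}
of $\l$ is the diameter of its horizontal projection. The number $k_B(\l)$ is half
the number of cyclic changes of $\ind_B$ along the visits of $\l$ to the plane
$\{y=0\}$. We use the conventions $0^0=1$ and $z^\infty=0$. Note that
$k_B=k_{B^c}$.

For $t\geq1$, both bridges have bounded density on $[0,3t/4]$ with respect to the
unconditioned process. They are reversible, and their increments are cyclically
stationary. In particular, their diameters divided by $\sqrt t$ have uniformly
exponential tails.

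\begin{lem}\label{lem:kmt}
For large $t$, one can couple $\beta_t$ and $\beta_t^\#$ so that their vertical
coordinates coincide and, with probability $1-O(1/t)$, they stay within distance
$t^{2/5}$ of each other.
\end{lem}

\begin{proof}
The coordinates are independent, so consider one horizontal coordinate. Given its
number $j$ of jumps, it is a simple random walk bridge of length $j$, run at the
ordered values of $j$ independent uniform times. By \cite{LTF}, such a discrete
bridge can be coupled within $O(\log j)$ of a Brownian bridge of duration $j$,
outside an event of probability $O(j^{-2})$. Outside an event of probability
$O(1/t)$, we have $j=2t+O(t^{2/3})$, and the counting process of the jumps is
within $O(t^{2/3})$ of a linear function. By the Brownian modulus of continuity,
the resulting time change and rescaling move the path by $O(t^{1/3}\log t)$.
\end{proof}

\subsubsection{Determinantal identities}

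For finite $E$, let $X_E$ and $Y_E$ be the $E\times E$ submatrices of $Q^{-1}$ and
$Q$.

\begin{lem}\label{lem:det}
For finite $E$, we have $\Id-\Ha_E=(X_EY_E)^{-1}$ and
$D_E'(z)=-\sum_xg_E(x)$. Moreover, $D_E(z)=\mu^\#(\phi_E)$ for $|z|<1$.
\end{lem}

\begin{proof}
For $f\in\V_E$, the quantity $\|f-P_{E^c}f\|^2$ is the least energy of a function
equal to $f$ on $E$. This is $\langle f,X_E^{-1}f\rangle$, so
$Y_E(\Id-\Ha_E)=X_E^{-1}$. The formula for $D_E'$ is the derivative of a
log-determinant.

Let $f\in\V_E$. The even extension to $\Z^2\times\R$ of $e^{-yQ}(f-P_{E^c}f)$ is
harmonic off $E\times\{0\}$ and vanishes at infinity. Hence $-P_{E^c}f=H_2f$,
where $H_2$ is the hitting distribution of $E\times\{0\}$ from $E^c\times\{0\}$.
Similarly, $-P_E=H_1$ on $\V_{E^c}$, with $H_1$ the hitting distribution in the
other direction. So $\Ha_E=H_1H_2$.

Let $H_i^\lambda$ be the same kernels with killing at rate $\lambda$. A loop with
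$k_E=k\geq1$ splits into $2k$ legs at its alternate hitting times, and one leg
contains the root. Integrating over the position of the root replaces the kernel
of that leg by $-\partial_\lambda H_i^\lambda$. With $T$ the duration, the strong
Markov property gives
$$
\mu^\#\big(Te^{-\lambda T};\,k_E=k\big)=-\tfrac1k\,\partial_\lambda\Tr(H_1^\lambda H_2^\lambda)^k .
$$
Integrating over $\lambda>0$ yields $\mu^\#(k_E=k)=\Tr(\Ha_E^k)/k$. It remains to
multiply by $1-z^k$ and to sum over $k$.
\end{proof}

\subsection{A few words on entropies}\label{sec:entropy}

The ground state is Gaussian, with covariances $Q^{-1}/2$ for $\varphi$ and $Q/2$
for $\pi$. Write the eigenvalues of $X_EY_E$ as $4\nu^2$, with $\nu\geq1/2$. The
entropies of the reduced state are given by the following standard formulas (see
e.g.\ \cite{CHrev}), which may be taken as definitions:
\begin{align*}
S(E)&=\sum_\nu\big[(\nu+\tfrac12)\log(\nu+\tfrac12)-(\nu-\tfrac12)\log(\nu-\tfrac12)\big],\\
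S_n(E)&=\frac1{n-1}\sum_\nu\log\big[(\nu+\tfrac12)^n-(\nu-\tfrac12)^n\big].
\end{align*}

\begin{lem}\label{lem:entropy}
We have
$$
S(E)=\frac12\int_0^\infty\frac{D_E(-\tau^2)}{(1+\tau^2)^{3/2}}\,d\tau,
\qquad
S_n(E)=\frac1{2(n-1)}\sum_{j=1}^{n-1}D_E\Big(\cos^2\frac{\pi j}n\Big).
$$
\end{lem}

\begin{proof}
By Lemma~\ref{lem:det}, $D_E(z)=\sum_\nu\log\big(1+(1-z)(4\nu^2-1)\big)$. With
$s=\tau/\sqrt{1+\tau^2}$, this gives
\begin{equation}\label{eq:s}
D_E(-\tau^2)=\sum_\nu\log\frac{4\nu^2-s^2}{1-s^2},\qquad ds=(1+\tau^2)^{-3/2}d\tau .
\end{equation}
The first formula now follows from
$\int_0^1\log(p^2-s^2)\,ds=(p+1)\log(p+1)-(p-1)\log(p-1)-2$, used at $p=2\nu$ and
$p=1$. For the second, factor the difference of $n$-th powers and use
$|\nu+\frac12-e^{2i\pi j/n}(\nu-\frac12)|^2=1+(4\nu^2-1)\sin^2(\pi j/n)$.
\end{proof}

\begin{lem}\label{lem:ssa}
For real $z\leq0$ and finite sets $E,E'$, we have
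$D_E+D_{E'}\geq D_{E\cup E'}+D_{E\cap E'}$.
\end{lem}

\begin{proof}
For $0\leq s<1$, the matrix
$\left(\begin{smallmatrix}Q^{-1}&s\,\Id\\s\,\Id&Q\end{smallmatrix}\right)$ is
positive definite. By \eqref{eq:s}, $D_E(-\tau^2)+|E|\log(1-s^2)$ is the logarithm
of its principal minor indexed by two copies of $E$. The claim is therefore the
Hadamard--Fischer inequality.
\end{proof}

\section{A priori bounds}\label{sec:bounds}

Throughout this section, $0<\d<1$ is fixed and $z\in\Omega_\d$.

\subsection{Locality of the trace}

\begin{prop}\label{prop:local}
Let $E,E'\subset\Z^2$ be finite or infinite sets that coincide, and are regular,
in $\square(30r)$. For every bump $\chi$ at scale $r$,
$$
\Big|\sum_x\chi(x)\big(g_E(x)-g_{E'}(x)\big)\Big|\leq CM^{\d-1}.
$$
\end{prop}

\begin{proof}
By the maximum principle we may assume $|z|\geq1/4$. Choose $u$ with $u^2=z$, so
that $|u|$ is comparable to $M$.

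For $f\in\V_{E\cap\square(r)}$, let $p_E=R_Ef\in\V_E$ and
$p^*_E=-uP_{E^c}p_E\in\V_{E^c}$. Then
$$
P_E(p_E+up_E^*)=f,\qquad P_{E^c}(p_E^*+up_E)=0 .
$$
By \eqref{eq:sector}, both $|1-z\lambda|^{-2}$ and $|z|\lambda|1-z\lambda|^{-2}$
are bounded for $\lambda\in[0,1]$. The spectral theorem thus gives
$\|p_E\|+\|p_E^*\|\leq C\|f\|$.

Do the same for $E'$, and let $p=p_E-p_{E'}$ and $p^*=p_E^*-p_{E'}^*$. The source
$f$ cancels, and in $\square(30r)$ we get the homogeneous system
\begin{equation}\label{eq:system}
p^*=0,\quad Q(p+up^*)=0\ \text{ on }E;\qquad
p=0,\quad Q(p^*+up)=0\ \text{ on }E^c .
\end{equation}
The pair $U=(\wt p,\wt{p^*})$ depends linearly on $f$, and
$[U]_{18r}\leq C\|f\|$ by Lemma~\ref{lem:norms}.

Let $0<\lambda<1$, and apply Lemma~\ref{lem:step} below with $\rho=6r$ and then
with $\rho=2r$. On a subspace of functions $f$ of codimension at most
$C(M/\lambda)^{1+\d}$, we find
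$$
\|\chi p\|\leq C[U]_{2r}\leq C\lambda^2[U]_{18r}\leq C\lambda^2\|f\| .
$$
We also have $\|\chi p\|\leq C\|f\|$ for all $f$. By the min-max principle, the
$n$-th singular value of the endomorphism $f\mapsto\chi p$ of
$\V_{E\cap\square(r)}$ is at most
$$
C\min\big\{1,\ (M^{1+\d}/n)^{2/(1+\d)}\big\}.
$$
Since $\d<1$, its trace is $O(M^{1+\d})$. As $R_E=\Id+z\Ha_ER_E$, this trace
computed in the basis $(\ind_x)$ equals $z\sum_x\chi(x)(g_E(x)-g_{E'}(x))$. Divide
by $|z|$, which is comparable to $M^2$.
\end{proof}

\begin{lem}\label{lem:step}
Let $|z|\geq1/4$, $\rho\geq2$ and $0<\lambda<1$. Suppose that $E$ is regular in
$\square(4\rho)$. There are at most $C(M/\lambda)^{1+\d}$ homogeneous linear
conditions under which every solution of \eqref{eq:system} in $\square(4\rho)$
satisfies $[U]_\rho\leq C\lambda[U]_{3\rho}$.
\end{lem}

\begin{proof}
\emph{Step 1: a Caccioppoli inequality.} Let $\eta$ be a $C/\rho$-Lipschitz cutoff
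that equals $1$ on $\B(\rho)$ and vanishes outside $\B(2\rho-1)$. By
\eqref{eq:green} and \eqref{eq:system},
$$
\En(\wt p+u\wt{p^*},\eta^2\wt p)=0,\qquad \En(\wt{p^*}+u\wt p,\eta^2\wt{p^*})=0 .
$$
Let $I=\En(\eta\wt p)+\En(\eta\wt{p^*})$ and $J^2=\int_{\B(2\rho)}|U|^2$. We can
write $2\,\mathrm{Re}\,\En(\eta\wt p,\eta\wt{p^*})=tI$ with $t\in[-1,1]$. Adding the
two identities and using Lemma~\ref{lem:product}, we get
$$
|1+ut|\,I\leq CM\rho^{-1}J\big(I^{1/2}+\rho^{-1}J\big).
$$
Now $|1+ut|=|1-zt^2|/|1-ut|\geq c(1+|ut|^2)/(1+|ut|)\geq c/2$, by
\eqref{eq:sector}. Hence
\begin{equation}\label{eq:cacc}
[U]_\rho^2\leq CM^2\rho^{-2}\int_{\B(2\rho)}|U|^2 .
\end{equation}
Put $h=\lambda\rho/M$. In view of \eqref{eq:cacc}, it suffices to find
$O((\rho/h)^{1+\d})$ conditions that imply
\begin{equation}\label{eq:small}
\int_{\B(2\rho)}|U|^2\leq Ch^2[U]_{3\rho}^2 .
\end{equation}

\emph{Step 2: a Whitney decomposition.} Let $s_1$ be the smallest power of $2$
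that is at least $\max(h,s_0)$, and $s_2$ the largest one that is at most
$\rho/4$. If $s_1>s_2$, then either $h\geq c\rho$ or $\rho$ is bounded. In both
cases $\B(2\rho)$ splits into $O(\rho/h)$ boxes of diameter $O(h)$, and imposing
zero means on them gives \eqref{eq:small}.

Otherwise, start from the dyadic cubes of side $s_2$ of the upper half-space that
meet $\B(2\rho)$. Subdivide a cube $\cu$ as long as its side exceeds $s_1$ and
$3\cu$ meets $\partial E\times\{0\}$. By regularity, this produces $O(\rho/s)$
cubes of each side $s$, hence $O(\rho/s_1)$ cubes in all. A final cube is
\emph{bad} if $3\cu$ meets $\partial E\times\{0\}$, and \emph{good} otherwise.

\emph{Step 3: bad cubes.} A bad cube has side $s_1$, which is either $O(h)$ or
$O(1)$. It can therefore be cut into $O(s_1/h)$ boxes of diameter $O(h)$. We
require $U$ to have mean zero on each of them. These are $O(\rho/h)$ conditions in
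total, and under them the bad cubes contribute at most $Ch^2[U]_{3\rho}^2$ to
\eqref{eq:small}.

\emph{Step 4: good cubes.} If a good cube $\cu$ does not touch the plane
$\{y=0\}$, both components of $U$ are harmonic in $2\cu$. If it does, the sites
below $3\cu$ are all in $E$ or all in $E^c$. In the first case,
\eqref{eq:system} says that the odd reflection of $\wt{p^*}$ and the even
reflection of $\wt p+u\wt{p^*}$ are harmonic in $2\cu$. In the second case, the same
holds for $\wt p$ and $\wt{p^*}+u\wt p$. Passing from $U$ to these two harmonic
functions, or back, multiplies pointwise norms by at most $CM$.

Apply Lemma~\ref{lem:interior} to both functions, with $\e=(h/\rho)^{4}$ and with
$3\d/4$ in place of $\d$. This takes $O((\rho/h)^\d)$ conditions for each of the
$O(\rho/h)$ good cubes. Since $M\leq\rho/h$, the good cubes then contribute at most
$$
C\,\frac\rho h\,M^4\Big(\frac h\rho\Big)^{8}\int_{\B(3\rho)}|U|^2
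\leq Ch^2[U]_{3\rho}^2 .
$$
This proves \eqref{eq:small}.
\end{proof}

\subsection{Extracting the linear term}

\begin{prop}\label{prop:apriori}
Let $A$ be a polygon. There are functions $\widehat b(n_e;z)=O(M^{1+\d})$,
holomorphic in $z$ and depending on the edge only through $n_e$, such that
$\widehat b_A(z)=\sum_e|e|\,\widehat b(n_e;z)$ satisfies
$$
\big|D_{A_N}(z)-D_{A_N}(0)-N\widehat b_A(z)\big|\leq CM^{1+\d}\log N
\qquad(z\in\Omega_\d).
$$
\end{prop}

\begin{proof}
Let $d(x)$ be the distance from $x$ to the vertices of $A$. Fix a smooth function
$\vartheta:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.
For an edge $e$, use orthonormal coordinates $(s,t)$ in which
$e=[0,|e|]\times\{0\}$ and $\Pi_e=\{t\geq0\}$. Set
$$
\psi_e(s,t)=\ind_{0<s<|e|}\ \vartheta\Big(\frac{t}{\kappa\,s(|e|-s)}\Big),
\qquad \psi_0=1-\sum_e\psi_e ,
$$
where $\kappa>0$ is small. Derivatives of order $j$ of these functions are
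$O(d^{-j})$. Around a point $x$ of the support of $\psi_e$, the sets $A$ and $\Pi_e$
coincide up to distance $c\,d(x)$. Around a point $x$ of the support of $\psi_0$,
$A$ coincides with $\R^2$ or with $\emptyset$ up to distance $c\,d(x)$.

Take a Whitney partition of unity on a neighbourhood of $A$, whose piece near $x$
has diameter a small multiple of $d(x)$. Outside distance $O(1/N)$ from the
vertices, it has $O(\log N)$ pieces. After dilation by $N$, the product of a piece
with $\psi_e$ or $\psi_0$ is a bounded multiple of a bump, to which
Proposition~\ref{prop:local} applies. The $O(1)$ remaining sites are handled by
\eqref{eq:trivial}. Therefore
$$
\sum_xg_{A_N}(x)=\sum_e\sum_x\psi_e(x/N)\,g_{(\Pi_e)_N}(x)+O(M^{\d-1}\log N).
$$
Lemma~\ref{lem:halfplane} below evaluates the sums on the right. The left side is
$-D_{A_N}'(z)$. We integrate along the segment $[0,z]\subset\Omega_\d$, whose length
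is at most $M^2$.
\end{proof}

\begin{lem}\label{lem:halfplane}
There is a holomorphic function $G(n_e;z)=O(M^{\d-1})$ such that
$$
\sum_x\psi_e(x/N)\,g_{(\Pi_e)_N}(x)=N|e|\,G(n_e;z)+O(M^{\d-1}\log N).
$$
\end{lem}

\begin{proof}
Up to a lattice translation, $(\Pi_e)_N$ does not depend on $N$. Let $L$ be the
length of the primitive lattice vector along $e$. The half-plane consists of rows
$j=0,1,\dots$ at heights $j/L$, and the sites in each row are spaced by $L$. By
translation invariance, $g_{(\Pi_e)_N}$ takes a constant value $g(j)$ on row $j$.

Let $w(y)=L^{-1}\int\psi_e(s,y/L)\,ds$. On the line at height $t$, the derivatives
of $\psi_e$ are supported on a set of length $O(t)$, on which $d$ is comparable to
$t$. So $w$ is Lipschitz on $[0,\infty)$, has bounded support, and $w(0)=|e|/L$. For
the same reason, the Euler--Maclaurin formula to third order shows that the sum of
$\psi_e(x/N)$ over row $j$ is $Nw(j/N)+O((1+j)^{-2})$. By \eqref{eq:trivial}, the
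sum in the statement is
$$
N\sum_jw(j/N)\,g(j)+O(M^{-2}).
$$

Let $\zeta$ be supported in $[r/2,2r]$, bounded by $C$, and $C/r$-Lipschitz. We
claim that
\begin{equation}\label{eq:rows}
\Big|\sum_j\zeta(j)g(j)\Big|\leq CM^{\d-1}/r .
\end{equation}
Indeed, complete $j$ to integer linear coordinates $(i,j)$ on $\Z^2$. The function
$\zeta(j)(1-|i|/r)_+$ is a sum of $O(1)$ bounded multiples of bumps at scale $cr$,
around each of which the half-plane coincides with $\Z^2$.
Proposition~\ref{prop:local} with $E'=\Z^2$ gives \eqref{eq:rows}, because
$\sum_i(1-|i|/r)_+$ is comparable to $r$. For bounded $r$, we use
\eqref{eq:trivial} instead.

Now fix a smooth dyadic partition of unity $(\zeta_k)_{k\geq0}$ on $[0,\infty)$, and
put $G=L^{-1}\sum_k\sum_j\zeta_k(j)g(j)$. By \eqref{eq:rows}, this series converges
locally uniformly and is $O(M^{\d-1})$. The function $N(w(j/N)-w(0))\zeta_k(j)$ is
$\min(2^k,N)$ times a function to which \eqref{eq:rows} applies with $r=2^k$. Finally,
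$\sum_k2^{-k}\min(2^k,N)=O(\log N)$.
\end{proof}

\section{The determinant in the unit disc}\label{sec:disc}

In this section, $|z|\leq z_0<1$.

\subsection{Localizing loops at the corners}

Let $A$ be a polygon. We subtract from $\phi_{NA}$ the contribution of its edges:
$$
\Psi_N(\l)=\phi_{NA}(\l)-\sum_e\ind_{x(\l)\in N\Sigma_e}\,\phi_{N\Pi_e}(\l).
$$
If $v$ is an endpoint of $e$, let $\Sigma_{e,v}$ be the half-plane obtained from
$\Sigma_e$ by dropping the constraint at the other endpoint. The analogue of $\Psi_N$
for a wedge is
$$
\Psi^v(\l)=\phi_{W_v}(\l)-\sum_{e\ni v}\ind_{x(\l)\in\Sigma_{e,v}}\,\phi_{\Pi_e}(\l).
$$
For $A,B$ as in Theorem~\ref{thm:mi}, we also let
$\Xi_N=\phi_{NA}+\phi_{NB}-\phi_{NA\cup NB}$.

\begin{lem}\label{lem:anchor}
Let $\l$ be a loop of width $W$. Each of $\Psi_N$, $\Psi^v$ and $\Xi_N$ vanishes on
$\l$ unless $\l$ meets the plane and $x(\l)$ is within $CW$ of, respectively, a vertex
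of $NA$, the point $v$, or the origin. If $W<cN$, then $\Xi_N(\l)=0$, and $\Psi_N(\l)$
is the sum of the functions $\Psi^v$ translated from $v$ to $Nv$.
\end{lem}

\begin{proof}
The function $\Xi_N$ vanishes unless $\l$ visits both $NA\times\{0\}$ and
$NB\times\{0\}$. This gives both of its properties.

Consider the closed disc of radius $W$ around $x(\l)$. The term of $\Psi_N$ indexed by
$e$ vanishes unless this disc meets $Ne$, and $\phi_{NA}$ vanishes unless it meets some
edge. For $W\geq cN$, this proves the first claim. Suppose that $W<cN$ and that the disc
meets $Ne$. If $x(\l)$ is farther than $CW$ from all vertices, then the disc meets no
other edge, $x(\l)\in N\Sigma_e$, and $NA$ coincides with $N\Pi_e$ in the disc. So
$\Psi_N(\l)=0$. The same argument applies to $\Psi^v$. If instead $x(\l)$ is within $CW$
of $Nv$, then for $c$ small enough $\Psi_N$ agrees term by term with the translate of
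$\Psi^v$, and the other translates vanish.
\end{proof}

\begin{lem}\label{lem:wedge}
For all $t>0$, we have $m_t(\Psi^v)=-a(\theta_v;z)/2$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:anchor}, the integral converges. By Brownian scaling and isotropy, it
depends only on $\theta_v$. As $k_B=k_{B^c}$, it takes the same value at $\theta_v$ and
at $2\pi-\theta_v$. The sides of the wedges $\Pi\cap\Pi'$ and $\Pi\cup\Pi'$ are opposite
rays. Their two functions $\Psi^v$ therefore add up, almost everywhere, to
$\phi_{\Pi\cap\Pi'}+\phi_{\Pi\cup\Pi'}-\phi_\Pi-\phi_{\Pi'}$. Compare with
\eqref{eq:az}.
\end{proof}

\subsection{Convergence of the loop masses}

\begin{lem}\label{lem:compare}
If $\Phi$ is one of $\Psi_N$, $\Psi^v$ or $\Xi_N$, then
$|m_t^\#(\Phi)-m_t(\Phi)|\leq Ct^{-\gamma}$ for all $t\geq1$.
\end{lem}

\begin{proof}
Suppose first that $\Phi$ is $\Psi_N$ or $\Xi_N$, and that $t>N^{11/5}$. Cut a bridge into
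$O(t/N^2)$ pieces of duration at most $N^2$. The diameter of each piece has third moment
$O(N^3)$. Hence the roots for which the loop meets a given ball of radius $CN$ have
expected volume $O(Nt)$. The roots that contribute to an edge term also have expected
volume $O(Nt)$. So both masses are $O(Nt^{-1/2})=O(t^{-1/22})$.

In the remaining cases, we may assume that $t$ is large, since both masses are bounded by
Lemma~\ref{lem:anchor}. All the sets involved then have the corkscrew property up to
radius $t^{11/25}$. We may discard bridges of diameter above $\sqrt t\log^2t$. By
Lemma~\ref{lem:anchor}, the roots are then confined to a deterministic set of volume
$O(t^{3/2}\log^6t)$.

Couple the bridges by Lemma~\ref{lem:kmt}, and match a root $w\in\R^3$ with the nearest
point of $\Z^2\times\R$. Outside an event of probability $O(1/t)$, the two loops visit the
plane at the same times, and stay within $2\e$ of each other, where $\e=t^{2/5}$. Rounding
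the root changes an indicator of $\Sigma_e$ or $\Sigma_{e,v}$ only on a set of volume
$O(t\log^4t)$. It thus suffices to prove the following, for each set $B$ appearing in
$\Phi$ and uniformly in $w$: with probability $1-O(t^{-\gamma})$, the values of $k_B$ for
the two loops are either equal, or both at least $c\log t$. Indeed, in the second case the
values of $\phi_B$ differ by at most $2z_0^{c\log t}$.

Call a visit of the Brownian loop to the plane \emph{deep} if it occurs farther than $3\e$
from $\partial B$. At a deep visit, both loops are on the same side of $\partial B$. So the
two values of $k_B$ are equal unless the Brownian loop comes within $3\e$ of
$\partial B\times\{0\}$. By reversibility, we may suppose that this happens before time
$t/2$. By absolute continuity up to time $3t/4$, we may replace the bridge by a Brownian
motion.

Stop this motion at its first approach, near a point $o\in\partial B\times\{0\}$. Consider
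the dyadic radii $r$ between $C\e$ and $t^{11/25}$; there are at least $c\log t$ of them.
By the corkscrew property, between its exits from the balls of radii $r$ and $2r$ around
$o$, the motion makes a deep visit to $B$ and then one to $B^c$ with conditional
probability bounded below. A binomial estimate shows that, with probability
$1-O(t^{-\gamma})$, this happens for at least $c'\log t$ radii. The largest ball is left
within time $t/4$, except with probability $O(1/t)$. On these events, both loops make at
least $c'\log t$ round trips.
\end{proof}

\subsection{Convergence of the determinants}

\begin{prop}\label{prop:disc}
Let $A$ be a polygon. Uniformly for $|z|\leq z_0$,
$$
D_{A_N}(z)=Nb_A(z)-a_A(z)\log N+c_A(z)+O(N^{-\gamma}),
$$
where $b_A(z)$ has the form $\sum_e|e|\,b(n_e;z)$. For $A,B$ as in Theorem~\ref{thm:mi},
the function $D_{A_N}+D_{B_N}-D_{A_N\cup B_N}$ converges to $\mu(\Xi_1)$.
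\end{prop}

\begin{proof}
By Lemma~\ref{lem:det}, $D_{A_N}$ is the sum of $\mu^\#(\Psi_N)$ and of the masses of the
edge terms. The strip $N\Sigma_e$ is a disjoint union of $N|e|/L$ lattice translates of a
strip of width $L$, where $L$ is the primitive length along $e$. Hence the edge term has
mass $N|e|\,b(n_e;z)$. This is finite, because its $m_t^\#$ mass per unit length is
$O(t^{-1/2})$ for large $t$, and $O(t^2)$ for small $t$ as the loop must jump twice.

We split $\mu^\#(\Psi_N)$ at $t=N$. Loops of duration at most $N$ and width at least $cN$
contribute $O(e^{-c\sqrt N})$. By Lemmas~\ref{lem:anchor}, \ref{lem:wedge}
and~\ref{lem:compare},
\begin{align*}
\int_0^Nm_t^\#(\Psi_N)\frac{dt}t
&=\sum_v\int_0^Nm_t^\#(\Psi^v)\frac{dt}t+O(e^{-c\sqrt N})\\
&=-\tfrac12a_A(z)\log N+c'(z)+O(N^{-\gamma}).
\end{align*}
For the other part, Lemma~\ref{lem:compare} and Brownian scaling give
\begin{align*}
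\int_N^\infty m_t^\#(\Psi_N)\frac{dt}t
&=\int_{1/N}^\infty m_t(\Psi_1)\frac{dt}t+O(N^{-\gamma})\\
&=-\tfrac12a_A(z)\log N+c''(z)+O(N^{-\gamma}).
\end{align*}
The last step uses that $m_t(\Psi_1)=-a_A(z)/2+O(t)$ for small $t$, by
Lemmas~\ref{lem:anchor} and~\ref{lem:wedge}, and that $m_t(\Psi_1)=O(t^{-1/2})$ for large
$t$.

The same splitting applies to $\mu^\#(\Xi_N)$. The first part is now negligible, and the
second converges to $\mu(\Xi_1)$.
\end{proof}

\section{A corner law}\label{sec:law}

\subsection{On the corner function}

\begin{prop}\label{prop:corner}
Let $\theta\neq\pi$ be an angle of a polygon. The function $a(\theta;\cdot)$ extends
holomorphically to $\C\setminus[1,\infty)$, and is $O(M^{1+\d})$ on each $\Omega_\d$. It is
non-negative on the negative axis and positive at $0$. In particular, \eqref{eq:a}
converges and $a(\theta)>0$.
\end{prop}

\begin{proof}
Let $A$ be any polygon. Comparing Propositions~\ref{prop:apriori} and~\ref{prop:disc}, we
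see that $\widehat b_A=b_A-b_A(0)$ on $\{|z|\leq1/2\}$. The functions
$$
\big(D_{A_N}(z)-D_{A_N}(0)-N\widehat b_A(z)\big)/\log N
$$
are $O(M^{1+\d})$ on $\Omega_\d$, and converge near $0$ to $a_A(0)-a_A(z)$. By Vitali's
theorem, they converge on all of $\Omega_\d$. So $a_A$ extends to each $\Omega_\d$ with the
same bound. Together with the unit disc, these domains cover $\C\setminus[1,\infty)$.
Moreover, for $z\in\Omega_\d$,
\begin{equation}\label{eq:pointwise}
D_{A_N}(z)=N\big(b_A(0)+\widehat b_A(z)\big)-a_A(z)\log N+o(\log N).
\end{equation}

We now isolate one angle, which we may take to be $\theta<\pi$. Let $A^0$ be the
parallelogram spanned by two lattice vectors $f_1,f_2$ at angle $\theta$. Let
$A^i=A^0\cup(A^0+f_i)$ for $i=1,2$, and let $A^3=A^1\cup A^2$, an L-shaped polygon. Then
$A^1\cap A^2=A^0$. The polygons $A^0$, $A^1$ and $A^2$ have the same angles, while $A^3$
has in addition one angle $\theta$ and one angle $2\pi-\theta$. Hence
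$2a(\theta;z)=a_{A^3}(z)-a_{A^0}(z)$, which gives the extension and its bound.

For each normal direction, the edges of $A^1$ and $A^2$ have the same total length as those
of $A^0$ and $A^3$. So for $z\leq0$, Lemma~\ref{lem:ssa} and \eqref{eq:pointwise} give
$$
0\leq D_{A^1_N}+D_{A^2_N}-D_{A^0_N}-D_{A^3_N}=2a(\theta;z)\log N+o(\log N).
$$

At $z=0$, $\phi_B$ is the indicator that the loop visits both $B\times\{0\}$ and
$B^c\times\{0\}$. This is a submodular function of $B$, so the integrand of \eqref{eq:az}
is non-negative. It equals $2$ on loops that meet the plane in $\Pi\setminus\Pi'$, in
$\Pi'\setminus\Pi$, and nowhere else. These loops have positive mass.
\end{proof}

\subsection{From the unit disc to the entropy}

\subsubsection{Mutual information}

\begin{thm}\label{thm:mi}
Let $A,B\subset\R^2$ be bounded Lipschitz domains with disjoint closures. Then
$S(A_N)+S(B_N)-S(A_N\cup B_N)$ converges to a limit $I(A,B)\in(0,\infty)$. This limit is
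invariant under the M\"obius maps of the plane that keep $A$ and $B$ bounded.
\end{thm}

\begin{proof}
Let $I_N=D_{A_N}+D_{B_N}-D_{A_N\cup B_N}$. Take a partition of unity on $A_N\cup B_N$ made of
$O(1)$ bounded multiples of bumps at scale $cN$. For small $c$, around each of these bumps the
union coincides with one of $A_N$ and $B_N$, and the other one is absent. By
Proposition~\ref{prop:local}, $I_N'=O(M^{\d-1})$ on $\Omega_\d$. As $I_N(0)$ is bounded, we get
$I_N=O(M^{1+\d})$.

By Proposition~\ref{prop:disc} and Vitali's theorem, $I_N$ converges on $\Omega_\d$ to the
analytic continuation of $\mu(\Xi_1)$. Since $\d<1$, dominated convergence applies in
Lemma~\ref{lem:entropy}, and the limit $I(A,B)$ exists. It is positive, because $I_N\geq0$ on
the negative axis by Lemma~\ref{lem:ssa}, while at $z=0$ we have $\Xi_1\geq1$ on the loops that
visit both sets.

A M\"obius map of the plane extends to a M\"obius map of $\R^3\cup\{\infty\}$ preserving
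$\{y=0\}$. This extension preserves $\mu$ and the numbers of round trips. It therefore preserves
$\mu(\Xi_1)$ for $|z|<1$, and hence its continuation.
\end{proof}

\subsubsection{Polygons}

\begin{thmmain}
For every polygon $A$ and every $\e>0$,
$$
S(A_N)=N\sum_e\sigma(n_e)|e|-\log N\sum_va(\theta_v)+O\big((\log N)^\e\big),
$$
with $a(\theta)>0$ for $\theta\neq\pi$. Each $S_n(A_N)$, for integer $n\geq2$, has an expansion
of the same form, with a constant term and an error $O(N^{-\gamma_n})$.
\end{thmmain}

\begin{proof}
The statement on $S_n$ follows from Lemma~\ref{lem:entropy} and Proposition~\ref{prop:disc},
with
$$
a_n(\theta)=\frac1{2(n-1)}\sum_{j=1}^{n-1}a\Big(\theta;\cos^2\frac{\pi j}n\Big).
$$

For $S$, fix $0<\d<1$ and consider on $\Omega_\d$ the remainder
$$
r_N(z)=D_{A_N}(z)-N\big(b_A(0)+\widehat b_A(z)\big)+a_A(z)\log N .
$$
Let $N\leq N'\leq N^2$. By Propositions~\ref{prop:apriori}, \ref{prop:disc}
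and~\ref{prop:corner},
$$
|r_N-r_{N'}|\leq CM^{1+\d}\log N\ \text{ on }\Omega_\d,\qquad
|r_N-r_{N'}|\leq CN^{-\gamma}\ \text{ on }\{|z|\leq1/2\}.
$$
The map $z\mapsto(\frac34-z)^{(1+\d)/2}$ sends $\Omega_\d$ conformally onto the right
half-plane. Hence a planar Brownian motion started at $-\tau^2$ reaches $\{|z|\leq1/2\}$ before
leaving $\Omega_\d$ with probability at least $c(1+\tau)^{-1-\d}$. On $\Omega_\d$, $|1-z|$ is
comparable to $M^2$. We can thus apply the two-constants theorem to the bounded holomorphic
function $(r_N-r_{N'})(1-z)^{-(1+\d)/2}/\log N$. This gives
$$
|r_N-r_{N'}|(-\tau^2)\leq C(1+\tau)^{1+\d}\,\log N\,
\exp\Big(-\frac{c\log N}{(1+\tau)^{1+\d}}\Big).
$$
Let $\bar r_N=\frac12\int_0^\infty r_N(-\tau^2)(1+\tau^2)^{-3/2}d\tau$. Integrating the last
bound, and rescaling $1+\tau$ by $(\log N)^{1/(1+\d)}$, we obtain
$$
|\bar r_N-\bar r_{N'}|\leq C(\log N)^{1-\frac{1-\d}{1+\d}}\leq C(\log N)^{2\d}.
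$$
Summing along the sequence $2^{2^j}$ yields $\bar r_N=O((\log N)^{2\d})$.

On the other hand, Lemma~\ref{lem:entropy} shows that
$$
\bar r_N=S(A_N)-N\sum_e\sigma(n_e)|e|+\log N\sum_va(\theta_v),
$$
where $a$ is given by \eqref{eq:a} and
$$
\sigma(n_e)=\frac12\int_0^\infty\frac{b(n_e;0)+\widehat b(n_e;-\tau^2)}{(1+\tau^2)^{3/2}}\,d\tau .
$$
These coefficients do not depend on $\d$, which can be taken arbitrarily small. The positivity
of $a$ was proved in Proposition~\ref{prop:corner}.
\end{proof}

\end{document}
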